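\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\bits{\{0,1\}}
\newcommand\Circ{{\sf Circ}}
\newcommand\sel{{\sf sel}}
\newcommand\LK{{\rm LK}}
\newcommand\prf{\noindent {\bf Proof:} }
\newcommand\qed{\begin{flushright} {\bf q.e.d.} \end{flushright}}

\begin{document}

\title{Circuit lower bounds are hard for\\ bounded depth Frege systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a Boolean function $f$ in $n$ variables, given by its truth table, the CNF
$\Circ(f,s)$ says that a circuit with $s$ gates computes $f$. A refutation of this
formula is a proof of a circuit lower bound for $f$.

We show that for every $d$ there is $\epsilon>0$ such that, for all $f$ and all
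$s\ge n^{1/\epsilon}$, depth $d$ Frege refutations of $\Circ(f,s)$ have size at least
$2^{s^\epsilon}$. Thus no super-polynomial circuit lower bound has bounded depth Frege
proofs of size quasi-polynomial in the length of the truth table. The result is
unconditional, and it remains true when the pigeonhole principle and a modular counting
principle are added as axiom schemes. The last step of the proof adapts the notion of pseudo-solutions,
introduced by Kraj\'{\i}\v{c}ek \cite{ENS} for extended Nullstellensatz, to computations
of circuits.
\end{abstract}

\section{Introduction}

Let $f:\bits^n\to\bits$ and $s\ge 1$. Consider circuits with inputs $1,\dots,n$ and with
binary gates $n+1,\dots,n+s$. Such a circuit is described by variables $w_{g,i,h}$
(the $i$-th argument of gate $g$ is $h<g$) and $o_{g,b,c}$ (the value of the operation of
$g$ on bits $b,c$). Its computation on $a\in\bits^n$ is described by variables $y_{a,g}$.
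The clauses of the CNF $\Circ(f,s)$ say:
\begin{itemize}
\item for each gate $g$ and $i=1,2$ exactly one $w_{g,i,h}$ is true,
\item $y_{a,h}=a_h$ for $h\le n$, and $y_{a,n+s}=f(a)$,
\item if $w_{g,1,h}$, $w_{g,2,h'}$, $y_{a,h}=b$ and $y_{a,h'}=c$, then $y_{a,g}=o_{g,b,c}$.
\end{itemize}
The formula has size $2^n(n+s)^{O(1)}$ and it is unsatisfiable iff $f$ has no circuit
with $s$ gates.

Razborov \cite{Raz95a,Raz98} initiated the study of the lengths of refutations of these
formulas as a way to measure how hard it is to prove NP $\not\subseteq$ P/poly. They are also
the central example in the theory of proof complexity generators \cite{ABRW,Kra04}.
Lower bounds are known for polynomial calculus \cite{Raz98,Raz15,GGRT}, for resolution
\cite{Raz,Raz04}, for resolution over $k$-DNFs with $k$ a small multiple of $\log s$
\cite{Raz15}, and for sum-of-squares \cite{AR} (the encodings vary somewhat).

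For bounded depth Frege systems the problem has stayed open, although exponential lower
bounds for these systems have been known for over thirty years \cite{KPW,PBI}. The arguments of
\cite{Raz98,Raz,Raz04} go through the weak pigeonhole principle, and that principle has
quasi-polynomial size bounded depth proofs. The closest result we know of is due to
Khaniki \cite{Kha}. It concerns certain formalizations of lower bounds against
$(\mbox{NP}\cap\mbox{coNP})$/poly, where every input has its own nondeterministic witness.
In $\Circ(f,s)$ all $2^n$ computations are determined by one short description.

We solve the problem for all constant depths. The system $\LK_d$ is the usual depth $d$
sequent calculus, recalled in Section \ref{systems}.

\begin{theorem} \label{main}
For every $d\ge1$ there is $\epsilon = 2^{-O(d)}$ such that for all $n\ge 4$, all
$s\ge n^{1/\epsilon}$ and all $f:\bits^n\to\bits$, every $\LK_d$-refutation of
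$\Circ(f,s)$ has size at least $2^{s^\epsilon}$.
\end{theorem}
For $s=n^{\omega(1)}$ the bound exceeds $2^{n^{O(1)}}$ at every constant depth.

\medskip

The last step of the proof is modeled on \cite{ENS}. A {\bf pseudo-solution} there is a sample
space of false solutions whose defects, called conflicts, cannot be reliably found by a
shallow decision tree. A short refutation is converted into a tree that does find
conflicts, after its unbounded disjunctions have been removed level by level by averaging.
In \cite{ENS} the samples are linear maps on polynomials. Our samples are tables of gate
values, and a conflict is a place where the table is not a computation of $f$.

The new ingredient is the way one level is removed. We replace a circuit by a polynomially
larger one that carries each bit among many decoys and keeps permuting them. The
permutations have to look independent on different inputs, yet the circuit must compute
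them from a short seed, and a proof can speak about all gates of that computation. We
arrange the computation so that any $k$ gates miss one whole source of randomness and one
whole layer of the wires. This suffices for a switching lemma.

Section \ref{systems} contains the basic definitions. Section \ref{pseudo} reduces the
lower bound to the existence of pseudo-solutions, using a lemma proved in Section
\ref{shuffle}. In Section \ref{example} we exhibit a pseudo-solution and deduce Theorem
\ref{main}. Section \ref{designs} adds counting axioms, and Section \ref{logic} discusses
consequences. General background can be found in \cite{prf}.

\smallskip
\noindent
{\bf A convention}: $[m]=\{1,\dots,m\}$, and logarithms are binary.

\section{Proof systems and schemes} \label{systems}

Formulas are built from literals by conjunctions and disjunctions of non-empty lists of
any length. Literals have depth $0$ and each connective adds $1$. The negation
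$\neg\varphi$ is defined by the DeMorgan rules. A {\bf line} is a finite set of formulas,
read as their disjunction.

An {\bf $\LK_d$-refutation} of a CNF $F$ is a sequence of lines that consist of formulas of
depth at most $d$ in the variables of $F$, and that ends with the empty line. Each line $\Gamma$
includes a clause of $F$, or includes a variable together with its negation, or follows from
earlier lines by one of these rules:
\begin{itemize}
\item {\bf cut}: the two premises are subsets of $\Gamma\cup\{\varphi\}$ and of
$\Gamma\cup\{\neg\varphi\}$;
\item {\bf $\bigvee$-rule}: $\bigvee_b\varphi_b\in\Gamma$ and the premise is a subset of
$\Gamma\cup\{\varphi_b\}$ for some $b$;
\item {\bf $\bigwedge$-rule}: $\bigwedge_b\varphi_b\in\Gamma$ and for every $b$ there is a
premise that is a subset of $\Gamma\cup\{\varphi_b\}$.
\end{itemize}
The {\bf size} is the number of symbols, each line contributing at least one. Refutations
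need not be tree-like. Every bounded depth Frege system is polynomially simulated by
some $\LK_d$, cf. \cite{prf}.

We shall work with circuits in which only some constants are left unspecified. Let
$\sel(b_1,b_2,b_3)$ be $b_2$ if $b_1=1$ and $b_3$ otherwise. Together with $0$ and $1$
this is a complete basis. Note that $\sel$ equals $1$ on exactly four triples.

\begin{definition}
A {\bf scheme} $C$ with $n$ inputs is an acyclic directed multigraph, whose edges are
called wires, with four kinds of nodes:
\begin{itemize}
\item {\bf fixed nodes} $0,1,a_1,\dots,a_n$, with no incoming wires,
\item {\bf key nodes}, with no incoming wires,
\item {\bf gates}, with three ordered incoming wires,
\item one {\bf sink}, with one incoming wire and no outgoing one.
\end{itemize}
The number of nodes is denoted $|C|$. In particular, $|C|>n$.
\end{definition}

Fix a scheme $C$ and $f:\bits^n\to\bits$. The {\bf sites} are the pairs $(a,v)$ with
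$a\in\bits^n$ and $v$ a node, except that for a key node $v$ all pairs $(a,v)$ are
identified into one site. An {\bf assignment} $Y$ gives an arbitrary bit to every key site
and every gate site. Fixed sites always have their intended values.

The {\bf state} in $Y$ of a gate site $(a,v)$ is the triple of values of its predecessors
$(a,u)$. The state of a sink site is the value of its predecessor, and the state of any other
site is its own value. A {\bf conflict} of $Y$ is
\begin{itemize}
\item a gate site whose value differs from $\sel$ of its state, or
\item a sink site $(a,v)$ whose state differs from $f(a)$.
\end{itemize}
The set $\Sigma_x$ of {\bf admissible states} of a site $x$ is $\bits^3$ for a gate,
$\bits$ for a key, the singleton of the intended value for a fixed site, and $\{f(a)\}$ for
the sink on input $a$.

A {\bf tree over $(C,f)$} is a decision tree that queries sites $x$ and branches according
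to $\Sigma_x$. Its {\bf height} is the maximum number of queries on a path. To run it on
$Y$, answer each query by the state of the site, but stop if the site is a conflict. In that
case $T(Y)$ is {\bf undefined}; otherwise $T(Y)$ is the label of the leaf reached.
{\em Throughout, $T(Y)\neq b$ means that $T(Y)$ is undefined or has a value other than $b$.}
A {\bf Boolean tree} has labels $0,1$, and $\neg T$ is $T$ with the labels flipped.

\begin{definition}
An {\bf interpretation of height $t$} of a CNF $F$ in $(C,f)$ consists of the following
trees of height at most $t$:
\begin{enumerate}
\item a Boolean tree $T_\ell$ for each literal $\ell$, with $T_{\neg\ell}=\neg T_\ell$,
\item for each clause, a tree labeled by literals of the clause such that
$T_\ell(Y)\neq0$ whenever this tree outputs $\ell$ on $Y$.
\end{enumerate}
\end{definition}

\begin{lemma} \label{interp}
If $s\ge3|C|$ then $\Circ(f,s)$ has an interpretation of height $4$ in $(C,f)$.
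\end{lemma}

\prf
Turn $C$ into a circuit with $s$ binary gates. Each gate of $C$ becomes three gates
computing $(b_1\wedge b_2)\vee(\neg b_1\wedge b_3)$. Each constant and each key node becomes
a gate with a constant operation, wired to the first input. The sink becomes a chain of
copying gates that uses up the remaining gates.

For a gate $g$ coming from a key node, the trees for $o_{g,b,c}$ and $y_{a,g}$ return the
value of the key. For a gate $g$ coming from a gate $v$ of $C$, the tree for $y_{a,g}$
queries $(a,v)$ and computes the value of $g$ from the state. All other variables get
their intended constant values; on the copying gates $y_{a,g}$ is $f(a)$.

A clause not satisfied by these constants speaks about one gate, coming from a node $v$, and
about its actual arguments on one input $a$. Query $(a,v)$ and its predecessors. If none of
them is a conflict then the gate is evaluated correctly, and the answers determine a
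literal of the clause whose tree has value $1$.
\qed

This lemma is all we use about the encoding. It holds equally, for example, when the wiring
is coded in binary, or when there are extra variables for the values of the arguments
of gates.

\section{Pseudo-solutions} \label{pseudo}

The next definition is the counterpart of \cite[Def.3.1]{ENS}.

\begin{definition}
Let $e\ge0$ and $0<\gamma\le1$. An {\bf $(e,\gamma)$-solution} of $(C,f)$ is a non-empty
set $\Omega$ of assignments such that every tree over $(C,f)$ of height at most $e$ is
defined on at least a $\gamma$-fraction of $\Omega$.
\end{definition}

\begin{theorem} \label{reduction}
Let $d\ge1$, $t\ge4$ and $e:=6t^{5^{d+2}}$. For every scheme $C$ there is a scheme $C^*$
with the same inputs and of size at most $(t|C|)^{2^{O(d)}}$ such that the following holds
for all $f$.

If a CNF $F$ has an interpretation of height $t$ in $(C^*,f)$ and an
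$\LK_d$-refutation of size at most $2^t$, then $(C,f)$ has no $(e,\gamma)$-solution for any
$\gamma>0$.
\end{theorem}
It is important that $e$ does not depend on $C$. The proof needs two notions and two lemmas.
They form a variant of the evaluation method of \cite{KPW,PBI}, with
partially defined trees as in \cite{k2}.

A {\bf selector} for a list $T_1,\dots,T_M$ of Boolean trees is a tree $S$ with labels in
$[M]\cup\{\infty\}$ such that, for all $Y$, $S(Y)=b$ implies
\begin{equation} \label{selector}
T_{b'}(Y)\neq1 \mbox{ for all } b'<b,\qquad\mbox{and}\qquad T_b(Y)\neq0 \mbox{ if } b\neq\infty.
\end{equation}

A {\bf projection} $\rho$ of $(C',f)$ to $(C,f)$ consists of a map $Y\mapsto Y^\rho$ from
assignments for $C$ to assignments for $C'$ and, for each site $x'$ of $C'$, a
{\bf simulating tree} of height at most $2$ over $(C,f)$ with labels in $\Sigma_{x'}$.
Whenever the simulating tree is defined on $Y$, the site $x'$ must not be a conflict of
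$Y^\rho$ and the output must be its state in $Y^\rho$.

For a tree $T$ over $(C',f)$ let $T^\rho$ be the tree over $(C,f)$ obtained by replacing
queries by simulating trees. The height at most doubles, and
$$
T^\rho(Y)=b\ \mbox{ implies }\ T(Y^\rho)=b .
$$
Consequently $T(Y^\rho)\neq b$ implies $T^\rho(Y)\neq b$, and so projections map selectors
to selectors and interpretations to interpretations.

\begin{lemma} \label{key}
There is a constant $c_0\ge1$ with the following property. For every scheme $C$ and $k\ge4$ there is a
scheme $C'$ with the same inputs and $|C'|\le(k|C|)^{c_0}$, and for every $f$ there is a
distribution of projections $\rho$ of $(C',f)$ to $(C,f)$, such that:
\begin{itemize}
\item for every list $T_1,\dots,T_M$ of Boolean trees over $(C',f)$ of height at most $k$,
the probability that $T_1^\rho,\dots,T_M^\rho$ has no selector of height at most $k^5$ is
less than $2^{-k-1}$.
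\end{itemize}
\end{lemma}
We prove this in Section \ref{shuffle}.

To define $C^*$ put $k_i:=t^{5^i}$ and
$C_{d+2}:=C$. For $i=d+1,\dots,0$ let $C_i$ be the scheme that Lemma \ref{key} gives for
$C_{i+1}$ and $k_i$. Put $C^*:=C_0$. By induction
$|C_i|\le(k_{d+2}|C|)^{(2c_0)^{d+2-i}}$, which gives the size bound in the theorem.

\begin{lemma} \label{eval}
Assume that $F$ has an interpretation of height $t$ in $(C^*,f)$. Let $\Phi$ be a set of
at most $2^{t+1}$ formulas of depth at most $d$ in the variables of $F$, closed under
subformulas. Let $\Pi$ be a sequence of at most $2^t$ lines, all subsets of $\Phi$, ending
with the empty line. Then there are the following trees over $(C,f)$, all of height at most
$k_{d+2}$.
\begin{enumerate}
\item An interpretation of $F$.
\item Boolean trees $T_\varphi$ and $T_{\neg\varphi}=\neg T_\varphi$ for $\varphi\in\Phi$.
For literals these are the trees of the interpretation. For a disjunction
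$\psi=\bigvee_b\varphi_b$ with $\psi$ or $\neg\psi$ in $\Phi$ there is a selector $S_\psi$ for
$(T_{\varphi_b})_b$, and $T_\psi$ is $S_\psi$ with the label $\infty$ replaced by $0$ and
all other labels by $1$.
\item For each line $\Gamma$, a selector $S_\Gamma$ for $(T_\varphi)_{\varphi\in\Gamma}$ and
the Boolean tree $T_\Gamma$ obtained from it in the same way. For the empty line these make
no queries.
\item A selector $S^*$ for the list of all $\neg T_\Gamma$, in the order of $\Pi$.
\end{enumerate}
\end{lemma}

\prf
We go through levels $i=1,\dots,d+2$. Level $i\le d$ consists of the disjunctions of depth
$i$, level $d+1$ of the lines, and level $d+2$ of the one list in item 4.

Before level $i$ all trees built so far are over $(C_{i-1},f)$ and have height at most
$k_{i-1}$. Level $i$ asks for selectors for at most $2^{t+1}\le 2^{k_{i-1}+1}$ lists of
such trees. By Lemma \ref{key} and averaging, one projection to $(C_i,f)$ provides selectors
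of height at most $k_i$ for all of them. Apply it also to all earlier trees. Their heights
become at most $2k_{i-1}\le k_i$ and their properties are preserved.
\qed

\noindent
{\bf Proof of Theorem \ref{reduction}:}
Apply Lemma \ref{eval} to the refutation and the set of its subformulas. We describe a
tree $T^*$ that runs at most six of the resulting trees in succession and is undefined on
every $Y$. Its height is at most $e$, so this proves the theorem. While describing $T^*$ we assume
that all trees it runs are defined on $Y$, and we derive a contradiction.

First run $S^*$. The tree of the empty line is constantly $0$, so $S^*(Y)$ is a line
$\Gamma$. Then run $S_\Gamma$. By (\ref{selector}) it outputs $\infty$, and we have:
\begin{itemize}
\item[(i)] $T_\varphi(Y)\neq1$ for all $\varphi\in\Gamma$,
\item[(ii)] $T_\Delta(Y)\neq0$ for all lines $\Delta$ preceding $\Gamma$.
\end{itemize}
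To {\em inspect} a premise $\Delta\subseteq\Gamma\cup\{\varphi\}$ means to run $S_\Delta$,
which by (ii) outputs some $\chi\in\Delta$, and then to run $T_\chi$, which outputs $1$.
By (i), $\chi=\varphi$. Hence an inspection establishes $T_\varphi(Y)=1$.

The rest of $T^*$ depends on how $\Gamma$ was obtained.
\begin{itemize}
\item $\Gamma$ includes a clause of $F$. Run the tree of the clause and then the tree of the
literal it outputs. The latter gives $1$, contrary to (i).
\item $\Gamma$ includes $\ell$ and $\neg\ell$. Run $T_\ell$. Either value contradicts (i).
\item Cut on $\varphi$. Inspect both premises. Then $T_\varphi(Y)=T_{\neg\varphi}(Y)=1$,
which is impossible.
\item The $\bigvee$-rule for $\psi=\bigvee_b\varphi_b$. Inspect the premise and run $S_\psi$.
It cannot output $\infty$, so $T_\psi(Y)=1$, contrary to (i).
\item The $\bigwedge$-rule for $\psi=\bigwedge_b\varphi_b$. Run $S_{\neg\psi}$. By (i) it
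outputs some $b\neq\infty$, and so $T_{\varphi_b}(Y)\neq1$. Inspecting the $b$-th premise
gives a contradiction.
\end{itemize}
\qed

\section{Shuffling a scheme} \label{shuffle}

This section proves Lemma \ref{key}. We start with a switching lemma for truly random
permutations. Its proof is an adaptation of Razborov's encoding proof \cite{Raz95b} of
H{\aa}stad's lemma \cite{Has}.

Let $B_1,\dots,B_M$ be $0/1$-valued functions on a finite product $\prod_{x}\Sigma_x$.
Their {\bf canonical tree} queries coordinates in stages. Given the answers $\alpha$
obtained so far, it takes the first $i$ such that $B_i$ restricted by $\alpha$ is not
identically $0$. If there is no such $i$ it outputs $\infty$. If the restricted function
is identically $1$ it outputs $i$. Otherwise it queries all coordinates on which the
restricted function depends, and the next stage begins. On every point $X$ the tree outputs
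the least $i$ with $B_i(X)=1$, or $\infty$ if there is none.

\begin{lemma} \label{switch}
Let $w,\tau\ge1$ and $|\Sigma_x|\le8$ for all $x$. For each $x$ fix a word over
$\Sigma_x\cup\{*\}$ with exactly one $*$ and at least $w(\tau+64)$ occurrences of every letter
of $\Sigma_x$. For each position $\lambda$ in the word let $\xi_{x,\lambda}$ be a variable ranging
over $\Sigma_x$. Let $B_1,\dots,B_M$ be $0/1$-valued functions, each of at most $w$ of
these variables.

Let $\eta$ be the partial assignment obtained by permuting the words uniformly and
independently. Let $B_i^\eta(X)$ be the value of $B_i$ on $\eta$ with the star of each word
$x$ replaced by $X_x$. Then the canonical tree of $B_1^\eta,\dots,B_M^\eta$ has height at
least $\tau$ with probability at most $2^{-\tau}$.
\end{lemma}

\prf
Note that $\eta$ is uniform on the set $H$ of all tuples of rearrangements of the words.
For each bad $\eta$ fix a path with at least $\tau$ queries, and cut it at the end of the
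stage in which the $\tau$-th query is made. Say it has $u\ge\tau$ queries in $J\le\tau$
stages, which treat $B_{i_1},\dots,B_{i_J}$.

If $x$ is queried in stage $h$ then the star of the word $x$ is at a variable of $B_{i_h}$.
Choose letters $\sigma_x$, for the $x$ queried in stage $h$, that together with the answers from
the earlier stages make $B_{i_h}^\eta$ identically $1$. For each of the $u$ queried $x$
choose a position $p_x$ in the word $x$ that carries $\sigma_x$ and is not a variable of any of
$B_{i_1},\dots,B_{i_J}$. There are at least $(64w)^u$ choices of the tuple $p$. Let
$\eta'\in H$ arise by exchanging, in each of these words, the star with the letter at $p_x$.

For each query record which of the variables of the current $B_{i_h}$ carried the star,
the answer on the path, and whether the query ends a stage. There are at most $(16w)^u$
records. We claim that $\eta'$ and the record determine $\eta$ and $p$.

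Suppose the original star positions for the stages before $h$ have been found. Overwrite them
in $\eta'$ by the recorded answers and call the result $\eta_h$. The function $B_{i_h}$
is $1$ on all completions of $\eta_h$, as it reads no position $p_x$. Every earlier
function is $0$ on some completion, namely on any one that puts $\sigma_x$ back at each
$p_x$. Thus $\eta_h$ determines $i_h$, and the record gives the star positions of stage $h$.
In the end we undo the exchanges, which yields $\eta$ and $p$.

Hence at most $4^{-u}|H|$ bad $\eta$ have a given value of $u$, and
$\sum_{u\ge\tau}4^{-u}\le2^{-\tau}$.
\qed

A small circuit cannot hold independent permutations for all inputs. Following Trevisan and
Xue \cite{TX}, we shall use the fact that the failure of switching is detected by a shallow
circuit. We combine it with the next theorem. A random bit string is {\bf $D$-wise independent} if any $D$ of
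its bits are uniformly distributed.

\begin{theorem}[Braverman \cite{Bra}] \label{braverman}
There is a constant $c_1$ such that for every depth $3$ circuit of size at most $N\ge2$ with
unbounded fan-in $\wedge,\vee$ gates, every $0<\delta\le1/2$ and
$D\ge(\log(N/\delta))^{c_1}$, the probabilities that the circuit accepts a uniform string
and a $D$-wise independent string differ by at most $\delta$.
\end{theorem}

\bigskip

We now construct $C'$. The construction is in the spirit of circuits protected against
probing and against $\mbox{AC}^0$ leakage \cite{ISW,FRRTV}. It uses Kilian's randomization of
products of permutations \cite{Kil}, and its wires resemble the isomorphism chains of
\cite{Kra10}.

Fix $C$ and $k\ge4$, and put
$$
K:=k+1,\qquad \tau:=3k,\qquad L:=2k(\tau+64).
$$
In the rest of this section {\em polynomial} means at most $(k|C|)^{O(1)}$, with an absolute
constant in the exponent.

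\medskip
\noindent
{\bf Arrays.} Let $\Lambda:=\{*\}\cup(\bits^3\times[L])$. An {\bf array} is a map
$A:\Lambda\to\bits$, and a permutation $\pi$ of $\Lambda$ acts on it by
$(\pi A)(\pi(\lambda))=A(\lambda)$. For a bit $y$ define arrays $A^0_y,\dots,A^3_y$ by
$$
A^i_y(*):=y,\qquad A^0_y(\sigma,h):=\sel(\sigma),\qquad
A^i_y(\sigma,h):=\sigma_i\quad(i=1,2,3).
$$
Applying $\sel$ entrywise to $A^1_{y_1},A^2_{y_2},A^3_{y_3}$ gives
$A^0_{\sel(y_1,y_2,y_3)}$. Each of the four arrays has exactly $4L$ ones outside $*$. Hence
for $i=1,2,3$ there is a permutation $\theta_i$ such that $\theta_iA^0_y=A^i_y$ for both
values of $y$.

Let $G$ be the graph obtained from $C$ by replacing every wire by a directed path of $K$
edges, {\bf numbered} $1,\dots,K$. For an edge $pq$ let $\theta_{pq}:=\theta_i$ if $pq$ is
the last edge of the $i$-th wire entering a gate. Otherwise let $\theta_{pq}$ be the identity.

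\medskip
\noindent
{\bf Permutations.} Fix a polynomial size circuit that turns a uniform string of polynomial
length into a permutation of $\Lambda$ whose distribution is within statistical distance
$2^{-\tau-n-1}/|G|$ of uniform, $|G|$ being the number of vertices. (Choose the images one by
one, using residues of long binary numbers.) A {\bf block} consists of one such string for
each vertex of $G$.

For each $j\in[K]$ we take a string $R_j$ of $2^n+1$ blocks, one for each $a\in\bits^n$ and
one {\bf common} block. For $a\in\bits^n$ and a vertex $p$ let the permutation $z_{j,p}(a)$ be
\begin{itemize}
\item the identity, if $p$ is a fixed node or the sink,
\item the one given for $p$ by the common block of $R_j$, if $p$ is a key node,
\item the one given for $p$ by the block $a$ of $R_j$, otherwise.
\end{itemize}
We usually omit $a$. For vertices $p$ and edges $pq$ put
$$
g_p:=z_{K,p}\cdots z_{1,p},\qquad \pi_{0,pq}:=\theta_{pq},\qquad
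\pi_{j,pq}:=z_{j,q}\,\pi_{j-1,pq}\,z_{j,p}^{-1}.
$$
Then
\begin{equation} \label{flat}
\pi_{K,pq}=g_q\,\theta_{pq}\,g_p^{-1}.
\end{equation}
The scheme $C'$ will compute the $\pi_{j,pq}$ by this recursion, without forming the
products $g_p$.

The string $R_j$ is generated from the {\bf $j$-th seed}. Identify its bit positions with
distinct elements of a field of characteristic $2$ that has less than twice as many
elements. The seed is a polynomial of degree less than $D$ over this field, and each bit is the first
coordinate of the corresponding value. For a uniform seed $R_j$ is $D$-wise independent.
The number $D$ is polynomial and it is fixed in the proof of Lemma \ref{cut}.

\medskip
\noindent
{\bf The scheme.} Apart from its fixed nodes, $C'$ consists of the following disjoint parts.
Permutations are represented by their $0/1$ matrices.
\begin{enumerate}
\item[(P1)] For each $j\in[K]$: key nodes for the $j$-th seed, and gates computing all
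$z_{j,p}(a)$ from this seed and $a$.
\item[(P2)] For each $j\in[K]$ and each edge $pq$: gates computing $\pi_{j,pq}$ from
$z_{j,p}$, $z_{j,q}$ and $\pi_{j-1,pq}$.
\item[(P3)] For each edge $pq$: gates that apply $\pi:=\pi_{K,pq}$ to the array $A$ at $p$ and
deliver the result to $q$. The entry $\lambda'$ of the result is computed by starting with
$b:=0$ and setting $b:=\sel([\pi(\lambda)=\lambda'],A(\lambda),b)$ for all $\lambda$ in turn.
If $q$ is inside a wire, the result is the array at $q$.
\item[(P4)] For each node $v$ of $C$: the array at $v$. For a key node it consists of
$|\Lambda|$ new key nodes. For a gate it consists of $|\Lambda|$ gates applied entrywise to the
three delivered arrays. For a fixed node with value $y$ it is $A^0_y$, read from fixed nodes
of $C'$. For the sink it is the delivered array, and the part consists of the sink of $C'$,
which reads the entry $*$.
\end{enumerate}
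The size of $C'$ is polynomial. The number of nodes in (P2)--(P4) does not depend on $D$.

\medskip
\noindent
{\bf The projection.} Choose the $K$ seeds uniformly and independently. For an assignment
$Y$ for $C$ define $Y^\rho$ as follows. Evaluate (P1) and (P2) correctly. On input $a$ give
each key node or gate $v$ the array $g_vA^0_{y}$, where $y$ is the value of $(a,v)$ in $Y$.
For a key node this does not depend on $a$. Finally evaluate (P3) correctly from these arrays.

By (\ref{flat}), if $(a,u)$ has value $y$ then the array at each inner vertex $p$ of a wire
leaving $u$ is $g_pA^0_y$. If this is the $i$-th wire entering a gate $v$, it delivers
$g_vA^i_y$. If it enters the sink, it delivers $A^0_y$. So conflicts of $Y^\rho$ occur
only in (P4), and there only for those $a$ and $v$ for which $(a,v)$ is a conflict of $Y$.

The simulating trees for sites on input $a$ are these. For fixed sites and in (P1) and (P2)
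they make no query. In (P3), on a wire from $u$ to $v$, they query both $(a,u)$ and $(a,v)$.
In (P4), at $v$, they query $(a,v)$. By the previous paragraph this defines a projection.

\bigskip

To analyze it, fix $j,c\in[K]$. A site of $C'$ {\bf avoids} $(j,c)$ if it lies neither in a
part (P1) or (P2) with index $j$, nor in a part (P2) or (P3) belonging to an edge
numbered $c$.

Take a copy of $G$ for each $a$, identify the copies of each key node, and delete all edges
numbered $c$. The remaining graph has one {\bf component} for each site $x$ of $C$. The
component consists of $x$ and of otherwise disjoint paths attached to $x$.

Fix all seeds except the $j$-th. Let $R$ be {\em any} string of the length of $R_j$, and let
$X\in\prod_x\Sigma_x$ be {\em any} tuple of admissible states of the sites of $C$. We do not
require that the states of neighboring sites agree. We define the {\bf $(R,X)$-state} of each
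site that avoids $(j,c)$.

Compute all permutations with $R$ in place of $R_j$. The state
$X_x$ prescribes a bit for $x$ and for every wire at $x$: for a gate, $(X_x)_i$ for the
$i$-th incoming wire and $\sel(X_x)$ for $x$ and the outgoing wires; for other sites, $X_x$
itself. Give each vertex $p$ of the component of $x$ the array $g_pA^0_y$, where $y$ is
the bit prescribed for it or for its wire. If $x$ is a gate, let the $i$-th array delivered to
it be $g_xA^i_{(X_x)_i}$. The $(R,X)$-state of a site is obtained by evaluating its part
on these data.

By (\ref{flat}), the arrays are transported correctly along every
edge not numbered $c$.

For an assignment $Y$ let $X(Y)_x$ be the state of $x$ in $Y$ if $x$ is not a conflict, and
some fixed admissible state otherwise. Comparing the definitions gives:
\begin{itemize}
\item[($\dagger$)] If $x'$ avoids $(j,c)$ and its simulating tree is defined on $Y$, then
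the output is the $(R_j,X(Y))$-state of $x'$.
\end{itemize}
Indeed, if neither end of a wire is a conflict then both ends prescribe for it the bit it
carries in $Y$.

A {\bf term} is a conjunction of at most $k$ conditions of the form ``site $x'$ has state
$\sigma$''. For a term $B$ all of whose sites avoid $(j,c)$, let $B^R(X)$ be its truth value
in the $(R,X)$-states.

\begin{lemma} \label{cut}
For a suitable polynomial $D$ the following holds. Fix $j,c$, all seeds but the $j$-th, and
a list $B_1,\dots,B_M$ of terms whose sites avoid $(j,c)$. With probability at least
$1-3\cdot2^{-\tau}$ over the $j$-th seed, some decision tree of height less than $\tau$
computes from $X$ the least $i$ with $B_i^{R_j}(X)=1$, or $\infty$ if there is none.
\end{lemma}

\prf
Delete every term that defines the same function of $(R,X)$ as an earlier one. Conditions on
fixed sites and on sites in (P1) are constant, so the number of remaining terms is at most
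$2^{P}$ for a polynomial $P$ not depending on $D$. Call $R$ {\em bad} if the canonical tree
of the functions $B_i^R$ has height at least $\tau$.

\smallskip
{\em Step 1: uniform permutations.} Suppose first that all permutations read from $R$ are
exactly uniform and independent. Follow a path in a component away from its site $x$. For an
edge $pq$ on the path, $\pi_{j-1,pq}$ is fixed. So, given the value of $z_j$ at the end nearer to $x$,
the value of $z_j$ at the farther end and $\pi_{j,pq}$ determine each other. It
follows that the $\pi_{j,pq}(a)$, for all $a$ and all edges not numbered $c$, are jointly
independent of the permutations $z_{j,x}$ at the sites $x$.

Condition on all these $\pi_{j,pq}(a)$. This fixes $\pi_{j',pq}(a)$ for every $j'$ on these
edges, and so it fixes the states of all sites in (P2) that avoid $(j,c)$. The permutations $g_x$
at the gate sites and key sites remain uniform and independent.

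For a gate site $x$ let $\xi_{x,\lambda}$ be the triple of entries at $\lambda$ of the
three delivered arrays. For a key site let it be the entry at $\lambda$ of the array at $x$.
Then $\xi_{x,g_x(*)}=X_x$, while $\xi_{x,g_x(\sigma,h)}$ is $\sigma$ for a gate and
$\sel(\sigma)$ for a key. Thus $(\xi_{x,\lambda})_\lambda$ is a uniformly permuted word in which every
letter occurs at least $L$ times and whose star is replaced by $X_x$.

After the conditioning, every array in a component is a fixed permutation of the array at its
site or of an array delivered to it. In the components of fixed sites and sink sites all
arrays are constant. So the state of a site in (P4) is a fixed function of at most one variable
$\xi_{x,\lambda}$. The state of a site in (P3) involves only the entries $A(\lambda)$ and
$A(\pi^{-1}(\lambda'))$, so it is a fixed function of at most two variables.

Hence each term is a
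fixed function of at most $2k$ variables. By Lemma \ref{switch} with $w=2k$, the canonical
tree has height at least $\tau$ with probability at most $2^{-\tau}$.

\smallskip
{\em Step 2: a uniform string.} At most $2^{n+1}|G|$ permutations are read from $R$. For
uniform $R$ their joint distribution is therefore within $2^{-\tau}$ of the one in Step 1.
So a uniform $R$ is bad with probability at most $2\cdot2^{-\tau}$.

\smallskip
{\em Step 3: a generated string.} Each $B_i^R(X)$ depends on at most $k$ coordinates of $X$ and on at most
$k+1$ blocks of $R$, namely the common block and the blocks of the inputs the term mentions.
The string $R$ is bad iff there are $J\le\tau$, indices $i_1,\dots,i_J$, and partial
assignments $\emptyset=\alpha_0\subset\dots\subset\alpha_J$ to coordinates of $X$ with
$\tau\le|\alpha_J|<\tau+k$, such that for all $h\le J$:
\begin{itemize}
\item for each $i<i_h$, the function $B_i^R$ restricted by $\alpha_{h-1}$ is identically $0$,
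\item $B_{i_h}^R$ restricted by $\alpha_{h-1}$ is not constant, and it depends exactly on
the coordinates set in $\alpha_h\setminus\alpha_{h-1}$.
\end{itemize}
Each of these conditions on a single term depends on at most $k+1$ blocks, so it is a CNF in
polynomially many bits of $R$. There are at most $2^n|C|$ sites, so the logarithm of the number
of choices of the $i_h$ and $\alpha_h$ is polynomial.

Hence the bad strings are recognized by
a depth $3$ circuit of size at most $2^{P'}$, where the polynomial $P'$ depends only on $k$ and $|C|$.
Put $D:=\lceil(P'+\tau)^{c_1}\rceil$. By Theorem \ref{braverman}, $R_j$ is bad with
probability at most $3\cdot2^{-\tau}$.
\qed

\noindent
{\bf Proof of Lemma \ref{key}:}
Regard the paths of $T_1,\dots,T_M$ that end with label $1$ as terms. List those of $T_1$
first, then those of $T_2$, and so on. A site is associated with at most one index $j$ and
at most one edge number $c$. As $K>k$, for every term there is a pair $(j,c)$ that all its
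sites avoid.

For each pair $(j,c)$ apply Lemma \ref{cut} to the sublist of terms avoiding it. All $K^2$
trees exist except with probability at most $3K^22^{-3k}<2^{-k-1}$. View them as trees over
$(C,f)$. Let $S$ run all of them and output the least $b$ such that one of them found a path
of $T_b$, or $\infty$ if none found a path. Its height is at most $K^2\tau\le k^5$.

Assume $S(Y)=b$. Then no conflict was met, so each of the $K^2$ trees ran as it does on
$X(Y)$. If $T_{b'}^\rho(Y)=1$, choose a pair $(j,c)$ avoided by the path of $T_{b'}$ that was
followed. By ($\dagger$) this term is true in the $(R_j,X(Y))$-states. The tree for $(j,c)$
therefore found it or an earlier term, and $b\le b'$.

If $b\neq\infty$ then, for some $(j,c)$, a path of $T_b$ with label $1$ is true in the
$(R_j,X(Y))$-states. By ($\dagger$), $T_b^\rho$ follows this path on $Y$ until it reaches the
leaf or meets a conflict. Thus $T_b^\rho(Y)\neq0$, and $S$ is a selector.
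\qed

\section{A combinatorial example} \label{example}

It remains to find a small scheme that has a pseudo-solution for every $f$. We use a
Nisan--Wigderson generator \cite{NW}, as in \cite{ABRW,Raz15}.

Fix a prime $r$; for
Theorem \ref{main} take $r=2$. Given $n,e\ge1$ choose a prime $q$ with $2en<q\le4en$. For
$a\in\bits^n$ put
$$
I_a:=\{(u,\ a_1+a_2u+\dots+a_nu^{n-1})\ :\ u\in{\bf F}_q\}\ \subseteq\ {\bf F}_q^2 .
$$
These sets have $q$ elements each, and two distinct ones share fewer than $n$ elements.

The key of the scheme $C_{n,e}$ is a table $\kappa:{\bf F}_q^2\to{\bf Z}_r$, with entries written
in binary. The scheme first computes the set $I_a$ from $a$ alone. For each $u$ it then picks the
entry of the row $u$ that lies in $I_a$, bit by bit, by chains of $\sel$ gates as in (P3).
Finally it outputs $1$ iff the picked entries sum to $1$ in ${\bf Z}_r$. Its size is
$(en)^{O(1)}$.

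Let $\Omega$ be the set of assignments obtained by taking any table $\kappa$ and evaluating
all gates correctly. On $\Omega$ the state of a key site depends on one entry of $\kappa$. The
state of any other site $(a,v)$ depends only on the entries in $I_a$ and on at most one
further entry. The only conflicts are sink sites, and the sink on input $a$ is not a conflict if
$\kappa$ satisfies the equation
$$
E_a:\qquad \sum_{i\in I_a}\kappa(i)=f(a)\quad\mbox{in }{\bf Z}_r .
$$

\begin{lemma} \label{base}
For every $f$ the set $\Omega$ is an $(e,r^{-e})$-solution of $(C_{n,e},f)$.
\end{lemma}

\prf
Run a tree of height at most $e$ on a uniform $\kappa$. At a query to a key site reveal its entry.
At a query to another site $(a,v)$ reveal all entries in $I_a$ and the one further entry.

When an input $a$ is met for the first time, at most $(e-1)n<q$ entries of $I_a$ have been
revealed. So $E_a$ holds with conditional probability $1/r$. With probability at least
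$r^{-e}$ the equations of all inputs met hold, and then the tree is defined.
\qed

\noindent
{\bf Proof of Theorem \ref{main}:}
Let $t\ge n\ge4$, let $e$ be as in Theorem \ref{reduction} and put $C:=C_{n,e}$. Then
$3|C^*|\le t^{b}$ for some $b=2^{O(d)}$ depending only on $d$. By Lemmas \ref{interp} and
\ref{base} and Theorem \ref{reduction}, for $s\ge t^b$ the formula $\Circ(f,s)$ has no
$\LK_d$-refutation of size at most $2^t$.

Put $\epsilon:=1/(2b)$. For $s\ge n^{1/\epsilon}$ the number $t:=\lceil s^\epsilon\rceil$
satisfies $n\le t\le s^{2\epsilon}$, and so $t^b\le s$.
\qed

\section{Designs and counting axioms} \label{designs}

The candidate pseudo-solutions in \cite[Sec.4]{ENS} pair a restriction with a design, that is,
with a linear map that sends $1$ to $1$ and annihilates the low degree multiples of the axioms. Pairing our
projections with a design strengthens Theorem \ref{main}. The use of designs against
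counting axioms goes back to \cite{BIKPP}.

For $m\ge2$ let $\LK_d^m$ be $\LK_d$ with the following additional initial lines, where the
$\varphi$'s are any formulas of depth less than $d$.
\begin{itemize}
\item {\bf Pigeonhole axioms}, for $N\ge1$: the line consisting of
$\bigwedge_{j\in[N]}\neg\varphi_{ij}$ for $i\in[N+1]$, and of
$\varphi_{ij}\wedge\varphi_{i'j}$ for $i\neq i'$ and $j\in[N]$.
\item {\bf Counting axioms}, for $N>m$ not divisible by $m$: the line consisting of
$\bigwedge_{U\ni i}\neg\varphi_U$ for $i\in[N]$, and of $\varphi_U\wedge\varphi_{U'}$ for
distinct intersecting $U,U'$. Here $U,U'$ range over the $m$-element subsets of $[N]$.
\end{itemize}

\begin{theorem} \label{counting}
For all $d\ge1$ and $m\ge2$ there is $\epsilon>0$ such that the conclusion of Theorem \ref{main} holds for
$\LK_d^m$.
\end{theorem}

Take the scheme of Section \ref{example} with a prime $r$ not dividing $m$, and identify
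$\Omega$ with the set of tables. Write $[\cdot]$ for the indicator of an event and ${\bf E}$ for the
average over $\Omega$. The following linear map on functions $g:\Omega\to{\bf Z}$ is a version of
Grigoriev's functional \cite{Gri}:
$$
\omega(g):=\sum_{A'\subseteq\bits^n,\ |A'|\le e}
{\bf E}\Big(g\cdot\prod_{a\in A'}(r[E_a]-1)\Big)\ \in\ {\bf Z}[1/r].
$$

\begin{lemma} \label{design}
Let $|A|\le e$ and assume that $g$ depends only on the entries in $\bigcup_{a\in A}I_a$ and
on at most $e$ further entries. Then
$$
\omega(g)=r^{|A|}\ {\bf E}\Big(g\cdot\prod_{a\in A}[E_a]\Big).
$$
\end{lemma}

\prf
Suppose $a\in A'\setminus A$. As $q>2en$, some entry of $I_a$ lies in no other $I_{a'}$ with
$a'\in A\cup A'$ and is not one of the further entries. Averaging over this entry shows that
the summand for $A'$ is $0$. The summands for $A'\subseteq A$ add up to the stated expression.
\qed

In particular $\omega(1)=1$. A {\bf run} of a tree is its sequence of queries and answers up to
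a leaf or a conflict. Lemma \ref{design} applies to the indicator of any tuple of runs
with at most $e$ queries in total, with $A$ the set of inputs of the non-key sites queried.
The value of $\omega$ on it is non-negative, and it is $0$ if one of the runs ends in a
conflict.

\medskip
\noindent
{\bf Proof of Theorem \ref{counting}:}
Choose the parameters as in the proof of Theorem \ref{main}, with $b$ now depending also on
$m$, and assume there is a refutation of size at most $2^t$. Let $\Phi$ consist of its
subformulas and of the formulas $\bigvee_i\varphi_{ij}$ for its pigeonhole axioms. Apply Lemma
\ref{eval} and put $k:=k_{d+2}$, so that $e=6k$.

Consider the tree that runs $S^*$ and then $S_\Gamma$ for the line $\Gamma$ found. Its runs
partition $\Omega$, so $\omega$ is positive on one of them, and this run ends in a leaf. By Lemma
\ref{design} there is an assignment $\alpha$ to the entries in the sets $I_a$ of this run, and
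to its at most $2k$ further entries, that forces the run and satisfies the equations $E_a$ of
its inputs. Then $\omega([\alpha])$ is an integer power of $r$. Put
$$
\mu(g):=\omega([\alpha]\cdot g)/\omega([\alpha])\ \in\ {\bf Z}[1/r].
$$
The map $\mu$ is linear and $\mu(1)=1$. Decomposing according to runs gives:
\begin{itemize}
\item[($\ddagger$)] Let $g,h$ be determined by the runs of trees of total height at most
$4k$. If $g\le h$ on all $Y\in\Omega$ extending $\alpha$ on which these trees are defined,
then $\mu(g)\le\mu(h)$.
\end{itemize}
Statements (i) and (ii) from the proof of Theorem \ref{reduction} hold, with the same line
$\Gamma$, for all $Y$ extending $\alpha$. If $\Gamma$ is not one of the new axioms, the rest
of $T^*$ has height at most $4k$ and is undefined on all these $Y$. Then ($\ddagger$) gives
$1\le0$. So $\Gamma$ is a new axiom.

Put $\nu(\varphi):=\mu([T_\varphi=1])$. Let $\psi=\bigvee_b\varphi_b$ be a disjunction with a selector
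$S=S_\psi$. We use ($\ddagger$) to prove two inequalities.

(a) {\em If $\neg\psi\in\Gamma$ then $\sum_b\nu(\varphi_b)\ge1$.} By (i), $S$ does not output
$\infty$, so $1\le\sum_b\mu([S=b])$. By (\ref{selector}), $\mu([S=b])\le\nu(\varphi_b)$.

(b) {\em If $\varphi_b\wedge\varphi_{b'}\in\Gamma$ for all $b\neq b'$ then
$\sum_b\nu(\varphi_b)\le1$.} Let $b'\neq b$. When the four trees $S$, $T_{\varphi_b}$,
$T_{\varphi_{b'}}$ and $T_{\varphi_b\wedge\varphi_{b'}}$ are defined, $S=b'$ and
$T_{\varphi_b}=1$ would make the last one equal to $1$, contrary to (i). Hence
$\mu([S=b'][T_{\varphi_b}=1])\le0$, and
$$
\nu(\varphi_b)\ \le\ \sum_{b'}\mu([S=b'][T_{\varphi_b}=1])\ \le\ \mu([S=b]).
$$
Now sum over $b$.

For a pigeonhole axiom (a) and (b) give $N+1\le\sum_{i,j}\nu(\varphi_{ij})\le N$. For a counting
axiom they give $\sum_{U\ni i}\nu(\varphi_U)=1$ for every $i$, so
$N=m\sum_U\nu(\varphi_U)\in m{\bf Z}[1/r]$ and $m$ divides $N$. Both conclusions are false.
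\qed

\section{Generators and bounded arithmetic} \label{logic}

A map that stretches its input is a {\bf hard generator} for a proof system if the system has
no short proof, for any particular string, that the string lies outside the range
\cite{ABRW,Kra04}. The scheme $C^*$ in the proof of Theorem \ref{main} does not depend on $f$,
and it defines a map from keys to truth tables. The CNF that states the gate equations of this
map and sets the output to $f$ has an interpretation of height $4$ in $(C^*,f)$, just as in
Lemma \ref{interp}. Taking $t=n^2$ we get, for each $d$, a generator with $n^{O(1)}$ input bits
and $2^n$ output bits all of whose formulas need $\LK_d$-refutations of size more than $2^{n^2}$.

The original motivation for the formulas $\Circ(f,s)$ came from bounded arithmetic. Razborov
\cite{Raz95a} showed, assuming strong pseudorandom generators exist, that the theory
$S^2_2(\alpha)$ proves no super-polynomial circuit lower bound. In that formalization $2^n$ is
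a number and the oracle $\alpha$ codes the circuit with its computations. Proofs in any of the
theories $T^i_2(\alpha)$ translate into constant depth refutations of size $2^{n^{O(1)}}$
(the Paris--Wilkie translation, cf. \cite{prf}). Hence, by Theorem \ref{main}, none of these
theories proves the unsatisfiability of $\Circ(f_n,s(n))$ for any sequence $f_n$ and any
super-polynomial $s(n)\le2^n$. No hypothesis is needed.

Our exponent $\epsilon$ decreases with $d$, so for a fixed polynomial $s$ the theorem covers
only finitely many depths. Also, Theorem \ref{counting} allows counting axioms but not counting
connectives, for which pseudo-solutions were invented \cite{ENS,Kra26}. Lower bounds for
resolution over parities and over polynomials of constant degree, for other formulas, were
recently proved in \cite{Braun,Pang}. Lemma \ref{key} has no analogue for a parity of many
trees, and we leave the following open.

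\begin{problem}
Does Theorem \ref{main} hold for $\mbox{AC}^0[p]$-Frege systems?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ABRW} M.~Alekhnovich, E.~Ben-Sasson, A.~A.~Razborov and A.~Wigderson, Pseudorandom
generators in propositional proof complexity, {\em SIAM J. Computing} {\bf 34} (2004).

\bibitem{AR} P.~Austrin and K.~Risse, Sum-of-squares lower bounds for the minimum circuit size
problem, {\em Computational Complexity Conference} (2023).

\bibitem{BIKPP} P.~Beame, R.~Impagliazzo, J.~Kraj\'{\i}\v{c}ek, T.~Pitassi and P.~Pudl\'ak, Lower
bounds on Hilbert's Nullstellensatz and propositional proofs, {\em Proc. London Math. Soc.}
{\bf 73} (1996).

\bibitem{Braun} K.~Braun, An exponential lower bound for the bit pigeonhole principle in
resolution over parities, arXiv:2609.23015 (2026).

\bibitem{Bra} M.~Braverman, Polylogarithmic independence fools $\mbox{AC}^0$ circuits,
{\em J. ACM} {\bf 57} (2010).

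\bibitem{FRRTV} S.~Faust, T.~Rabin, L.~Reyzin, E.~Tromer and V.~Vaikuntanathan, Protecting
circuits from computationally bounded and noisy leakage, {\em SIAM J. Computing} {\bf 43} (2014).

\bibitem{GGRT} M.~Garl\'{\i}k, S.~Gryaznov, H.~Ren and I.~Tzameret, The weak rank principle:
lower bounds and applications, arXiv:2608.08760 (2026).

\bibitem{Gri} D.~Grigoriev, Linear lower bound on degrees of Positivstellensatz calculus proofs
for the parity, {\em Theoretical Computer Science} {\bf 259} (2001).

\bibitem{Has} J.~H{\aa}stad, Almost optimal lower bounds for small depth circuits,
{\em STOC} (1986).

\bibitem{ISW} Y.~Ishai, A.~Sahai and D.~Wagner, Private circuits: securing hardware against
probing attacks, {\em CRYPTO} (2003).

\bibitem{Kha} E.~Khaniki, Nisan--Wigderson generators in proof complexity: new lower bounds,
{\em Computational Complexity Conference} (2022).

\bibitem{Kil} J.~Kilian, Founding cryptography on oblivious transfer, {\em STOC} (1988).

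\bibitem{Kra04} J.~Kraj\'{\i}\v{c}ek, Dual weak pigeonhole principle, pseudo-surjective functions,
and provability of circuit lower bounds, {\em J. Symbolic Logic} {\bf 69} (2004).

\bibitem{Kra10} J.~Kraj\'{\i}\v{c}ek, A form of feasible interpolation for constant depth Frege
systems, {\em J. Symbolic Logic} {\bf 75} (2010).

\bibitem{k2} J.~Kraj\'{\i}\v{c}ek, {\em Forcing with random variables and proof complexity},
Cambridge University Press (2011).

\bibitem{prf} J.~Kraj\'{\i}\v{c}ek, {\em Proof complexity}, Cambridge University Press (2019).

\bibitem{ENS} J.~Kraj\'{\i}\v{c}ek, Extended Nullstellensatz proof systems, {\em Proc. AMS}
{\bf 152} (2024), 4881--4892; arXiv:2301.10617.

\bibitem{Kra26} J.~Kraj\'{\i}\v{c}ek, Pseudo-solutions of polynomial systems and the lower bound
problem for $\mbox{AC}^0[p]$-Frege systems, arXiv:2609.35927 (2026).

\bibitem{KPW} J.~Kraj\'{\i}\v{c}ek, P.~Pudl\'ak and A.~Woods, An exponential lower bound to the
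size of bounded depth Frege proofs of the pigeonhole principle, {\em Random Structures and
Algorithms} {\bf 7} (1995).

\bibitem{NW} N.~Nisan and A.~Wigderson, Hardness vs randomness, {\em J. Computer and System
Sciences} {\bf 49} (1994).

\bibitem{Pang} S.~Pang, A degree--size relation for resolution over polynomials,
arXiv:2610.00837 (2026).

\bibitem{PBI} T.~Pitassi, P.~Beame and R.~Impagliazzo, Exponential lower bounds for the
pigeonhole principle, {\em Computational Complexity} {\bf 3} (1993).

\bibitem{Raz} R.~Raz, Resolution lower bounds for the weak pigeonhole principle,
{\em J. ACM} {\bf 51} (2004).

\bibitem{Raz95a} A.~A.~Razborov, Unprovability of lower bounds on circuit size in certain
fragments of bounded arithmetic, {\em Izvestiya: Mathematics} {\bf 59} (1995).

\bibitem{Raz95b} A.~A.~Razborov, Bounded arithmetic and lower bounds in Boolean complexity, in:
{\em Feasible Mathematics II}, Birkh\"auser (1995).

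\bibitem{Raz98} A.~A.~Razborov, Lower bounds for the polynomial calculus,
{\em Computational Complexity} {\bf 7} (1998).

\bibitem{Raz04} A.~A.~Razborov, Resolution lower bounds for perfect matching principles,
{\em J. Computer and System Sciences} {\bf 69} (2004).

\bibitem{Raz15} A.~A.~Razborov, Pseudorandom generators hard for $k$-DNF resolution and
polynomial calculus resolution, {\em Annals of Mathematics} {\bf 181} (2015).

\bibitem{TX} L.~Trevisan and T.~Xue, A derandomized switching lemma and an improved
derandomization of $\mbox{AC}^0$, {\em Conference on Computational Complexity} (2013).

\end{thebibliography}

\end{document}
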